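\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\VC}{VCdim}
\DeclareMathOperator{\fs}{fs}

\title{Largest ordered families with a forbidden submatrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
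\maketitle
\vspace{-3em}
\begin{abstract}
In the 1980s, Anstee, Frankl, F\"uredi and Pach conjectured that if $M$ is a fixed zero-one matrix with $k$ rows, then a zero-one matrix with $n$ rows, distinct columns and no submatrix equal to $M$ has $O(n^{k})$ columns. We prove this ordered version of the Sauer--Shelah lemma for every $M$. The exponent $k$ is optimal, even when the columns form a Sperner family.
\end{abstract}

\section{Introduction}

Let $[n]=\{1,\ldots,n\}$, and let $\binom{[n]}{k}$ be the layer consisting of all $k$-element subsets of $[n]$. A family $\cF\subseteq2^{[n]}$ has the \emph{trace} $\cF|_{S}=\{A\cap S:A\in\cF\}$ on a set $S$, and it \emph{shatters} $S$ when this trace is all of $2^{S}$. The maximum size of such a set $S$ is the \emph{VC-dimension} $\VC(\cF)$. By the Sauer--Shelah lemma~\cite{Sauer,Shelah,VC}, a family that shatters no $k$-set has at most $\sum_{j<k}\binom{n}{j}$ members.

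Several problems from the 1980s ask what becomes of this bound when the family carries more structure. The uniform case was raised by Frankl and Pach~\cite{FP}; see~\cite{CXYZ,TX,ZG} for recent work. For Sperner families, in which the members are incomparable under inclusion, Frankl~\cite{Frankl} conjectured that only the largest term $\binom{n}{k-1}$ is needed when $n\ge2k-2$. After the small cases in~\cite{AS,Frankl}, this was proved for fixed $k$ and large $n$ by Ge, Wang, Xu and Zhang~\cite{GWXZ}. This paper concerns the case where the members are listed in a linear order and the traces are required to appear in a prescribed order.

A list of distinct subsets of $[n]$ is the same thing as a zero-one matrix with $n$ rows and distinct columns. Given a zero-one matrix $M$, possibly with repeated columns, let $\fs(n,M)$ be the greatest length of a list whose matrix has no submatrix equal to $M$. Here rows and columns may be deleted but not permuted. Anstee and F\"uredi~\cite{AF} and Frankl, F\"uredi and Pach~\cite{FFP} proposed that prescribing the order costs at most one factor of $n$ over the Sauer--Shelah bound.

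\begin{conj}\label{conj:main}
Every fixed $k\times\ell$ zero-one matrix $M$ satisfies $\fs(n,M)=O(n^{k})$.
\end{conj}

The conjecture is easy when $k=1$ or $\ell=1$. In general, a pigeonhole argument of Frankl, F\"uredi and Pach~\cite{FFP} gives $O(n^{2k-1})$. Anstee~\cite{Anstee} lowered the exponent by an amount depending on $k$ and $\ell$, and Anstee and Chen~\cite{AC} verified the conjecture for several matrices with two rows. The best general bounds that we know of are due to M\'eroueh~\cite{Meroueh}, namely $n^{2+o(1)}$ for $k=2$ and $n^{5k/3-1+o(1)}$ for $k\ge3$.

We settle the conjecture for all $k$ and $\ell$, in the following form.

\begin{theorem}\label{thm:main}
For all integers $k,\ell\ge1$, there is a constant $C=C(k,\ell)$ with the following property. If $A_{1},\ldots,A_{N}$ are distinct subsets of $[n]$ and $N>Cn^{k}$, then the list can be cut into $\ell$ consecutive segments that all shatter the same $k$-set. In particular, $\fs(n,M)\le Cn^{k}$ for every $k\times\ell$ zero-one matrix $M$.
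\end{theorem}

\begin{rmk}
The exponent cannot be lowered, even for Sperner families. However the layer $\binom{[n]}{k}$ is listed, no $k$-set is shattered by two disjoint segments, and the $k\times2$ all-ones matrix does not occur. Our argument is by contradiction along a sequence of counterexamples, and we do not extract a value of $C$ from it.
\end{rmk}

The proof is by induction on $k$, for a more general statement in which every member occupies several intervals of time. The induction hypothesis enters through an ordered version of the lemma on restricted families in~\cite[Lemma~2.4]{GWXZ}. We also use the theorem from learning theory that some member of a family of bounded VC-dimension is singled out by boundedly many coordinates~\cite{CCT,HWLW}, the averaging argument behind Haussler's packing lemma~\cite{Haussler}, and random sampling in the manner of Clarkson and Shor~\cite{CS}. The comparison of an extremal example with its coarsenings was suggested by the proof of Marcus and Tardos~\cite{MT}, and the frames defined below are in the spirit of F\"uredi's delta-system method~\cite{Furedi}.

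\section{Proof of the main theorem}

\subsection{Some preliminary tools}

The symmetric difference of $A$ and $B$ is denoted by $A\triangle B$. An \emph{interval} is a nonempty closed bounded interval of $\mathbb{R}$, and the \emph{hull} of finitely many intervals is the smallest interval containing them. We quote two results.

\begin{lemma}[\cite{Sauer,Shelah,VC}]\label{lem:sauer}
A family of more than $\sum_{j<k}\binom{n}{j}$ subsets of $[n]$ shatters some $k$-set.
\end{lemma}

\begin{lemma}[\cite{HWLW}]\label{lem:witness}
Let $d\ge1$ and $\tau=40d^{2}$. Every family $\cH$ of VC-dimension at most $d$ on a finite set has a linear order with the following property. For each $U\in\cH$, there is a set $W(U)$ of size at most $\tau$ that meets $U\triangle U'$ for every later member $U'\in\cH$.
\end{lemma}

Lemma~\ref{lem:witness} is the bound of Hu, Wu, Li and Wang on the recursive teaching dimension. We only need that $\tau$ depends on $d$ alone, which was first shown by Chen, Cheng and Tang~\cite{CCT}. We keep the notation $\tau=40d^{2}$ throughout. Our first application of this lemma counts intervals.

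\begin{lemma}\label{lem:intervals}
Let $\cH\subseteq2^{Y}$ have VC-dimension at most $d$, where $Y$ is finite. Let $Q\subseteq\mathbb{R}$ be finite, and let $Q_{z}\subseteq\mathbb{R}$ have at most $\ell$ points for each $z\in Y$. For each $U\in\cH$, let $\cI_{U}$ be a collection of pairwise disjoint intervals, all of which meet $Q$. Suppose that the hull of $I$ and $I'$ meets $Q_{z}$ whenever $I\in\cI_{U}$, $I'\in\cI_{U'}$ and $z\in U\triangle U'$. Then
\[
\sum_{U\in\cH}|\cI_{U}|\le3|Q|+3(\tau\ell+1)|\cH|.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:intervals}]
Take the order and the sets $W(U)$ from Lemma~\ref{lem:witness}. From left to right, form $\lfloor|\cI_{U}|/3\rfloor$ triples of consecutive intervals of $\cI_{U}$. These triples have disjoint hulls. Call a triple \emph{good} if its hull avoids $Q_{z}$ for all $z\in W(U)$. Then $U$ has at least $|\cI_{U}|/3-1-\tau\ell$ good triples, so it suffices to show that there are at most $|Q|$ good triples altogether.

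List the good triples according to the order of $\cH$, breaking ties arbitrarily. The hull of a good triple of $U$ contains no interval of a later triple. This is clear if the later triple also belongs to $U$. If it belongs to $U'\ne U$, apply the hypothesis to some $z\in W(U)\cap(U\triangle U')$.

Now go through the list. At each triple, delete from $Q$ the points in the middle interval. We check that all intervals of the later triples still meet $Q$ after this step. Such an interval is unaffected unless it meets the middle interval. In that case, since it is not contained in the hull, it contains the first or the third interval of the triple, and neither of these has lost a point. Thus every step deletes at least one point, and there are at most $|Q|$ steps.
\end{proof}

\subsection{Reformulation of the problem and the proof of Theorem~\ref{thm:main}}

An \emph{$r$-timed family} is a family $\cF$ on a finite set in which every member is given a finite collection of at least $r$ pairwise disjoint intervals, called its \emph{occurrences}. Occurrences of different members may overlap in any way, and subfamilies keep the same occurrences. For an interval $I$, let $\cF[I]$ consist of the members having an occurrence contained in $I$. We say that $\cF$ \emph{shatters $S$ $\ell$ times} if there are $\ell$ pairwise disjoint intervals $I$ for which $\cF[I]$ shatters $S$. We will deduce Theorem~\ref{thm:main} from the next statement.

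\begin{theorem}\label{thm:timed}
For all $k,\ell,d\ge1$, there exist $r=r(k,\ell,d)$ and $C=C(k,\ell,d)$ such that the following holds for every $n\ge1$. If an $r$-timed family $\cF\subseteq2^{[n]}$ with $\VC(\cF)\le d$ shatters no $k$-set $\ell$ times, then $|\cF|\le Cn^{k}$.
\end{theorem}

The hypothesis will be used through the classical greedy piercing of intervals.

\begin{lemma}\label{lem:pierce}
If a timed family $\cF$ does not shatter $S$ $\ell$ times, then some set of fewer than $\ell$ points meets every interval $I$ for which $\cF[I]$ shatters $S$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pierce}]
It is enough to consider those $I$ that are hulls of occurrences, and there are finitely many of them. Choose one with the smallest right endpoint, record this endpoint, discard all intervals containing it, and repeat. The chosen intervals are pairwise disjoint, so fewer than $\ell$ points are recorded.
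\end{proof}

We begin with the case $k=1$.

\begin{lemma}\label{lem:base}
Let $r\ge3(\tau\ell+2)$. If an $r$-timed family $\cF$ on $n$ points has VC-dimension at most $d$ and shatters no singleton $\ell$ times, then $|\cF|\le2\ell n+1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $Q_{z}$ be the set given by Lemma~\ref{lem:pierce} for $\{z\}$, and let $Q=\bigcup_{z}Q_{z}$, so that $|Q|\le\ell n$. If $z\in A\triangle A'$, then the hull of an occurrence of $A$ and an occurrence of $A'$ meets $Q_{z}$. Hence each component of $\mathbb{R}\setminus Q$ contains occurrences of at most one member, and at most $\ell n+1$ members have an occurrence avoiding $Q$. Let $\cH$ consist of the other members. Lemma~\ref{lem:intervals} gives $r|\cH|\le3\ell n+3(\tau\ell+1)|\cH|$, and so $|\cH|\le\ell n$.
\end{proof}

From now on, fix $k\ge2$, $\ell$ and $d$, and assume Theorem~\ref{thm:timed} for $k-1$. Put
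\[
q=r(k-1,\ell,d),\qquad K=2kq,\qquad r=\max\{3(\tau q+2),\,2(kq+1)\}.
\]
Let $f(n)$ be the maximum size of an $r$-timed family on $[n]$ that has VC-dimension at most $d$ and shatters no $k$-set $\ell$ times. Suppose for a contradiction that $f(n)/n^{k}$ is unbounded. Then there are infinitely many $n$ such that $f(n)/n^{k}\ge f(m)/m^{k}$ for all $1\le m\le n$. For each such $n$, fix an extremal family $\cF$ and put $N=|\cF|=f(n)$.

All asymptotic notation refers to this sequence of values of $n$. We will pass to a subsequence finitely many times. A \emph{constant} is a number independent of $n$, and $\Omega(N)$ means at least a positive constant times $N$ for all large $n$. By the choice of the sequence,
\begin{equation}\label{eq:extremal}
n^{k}=o(N)\qquad\text{and}\qquad\bigl|\cF|_{Z}\bigr|\le f(|Z|)\le\Bigl(\frac{|Z|}{n}\Bigr)^{k}N\quad\text{for all }\emptyset\ne Z\subseteq[n].
\end{equation}
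To see that $|\cF|_{Z}|\le f(|Z|)$, give each trace the occurrences of one member that realizes it.

For $U\subseteq Y\subseteq[n]$, the \emph{restricted family} $\cF(Y,U)$ consists of all $A\in\cF$ with $A\cap Y=U$. The next lemma is the only place where the induction hypothesis is used.

\begin{lemma}\label{lem:residual}
For every $Y\subseteq[n]$, there are at most $C(k-1,\ell,d)n^{k}=o(N)$ pairs $(z,U)$ with $z\notin Y$ and $U\subseteq Y$ such that $\cF(Y,U)$ shatters $\{z\}$ $q$ times.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:residual}]
Fix $z$, and let $\cR\subseteq\cF|_{Y}$ be the family of the corresponding sets $U$. As occurrences of $U$, take $q$ disjoint intervals $I$ for which $\cF(Y,U)[I]$ shatters $\{z\}$. Then $\cR$ is $q$-timed and $\VC(\cR)\le d$. If $\cR[I]$ shatters a set $P$, then $P\subseteq Y$ and $\cF[I]$ shatters $P\cup\{z\}$. So $\cR$ shatters no $(k-1)$-set $\ell$ times, and $|\cR|\le C(k-1,\ell,d)n^{k-1}$.
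\end{proof}

We next show that, for suitable sets $Y$, most members lie close to a center of their restricted family. Put $R_{s}=s^{3}2^{s}$ for every integer $s\ge0$.

\begin{lemma}\label{lem:centers}
There are sets $[n]=Y_{0}\supseteq Y_{1}\supseteq\cdots$ with $|Y_{s}|=\lceil n/2^{s}\rceil$, and centers $c_{s}(U)\in\cF(Y_{s},U)$ for $U\in\cF|_{Y_{s}}$, with the following properties. For $A\in\cF$, write
\[
\pi_{s}(A)=A\cap Y_{s}\qquad\text{and}\qquad\sigma_{s}(A)=A\triangle c_{s}(\pi_{s}(A)),
\]
and let $\cF_{s}=\{A\in\cF:|\sigma_{s}(A)|\le R_{s}\}$. Then, for every constant $s\ge1$,
\begin{enumerate}[(i)]
\item $|\cF\setminus\cF_{s}|\le4\tau N/s$;
\item there are at most $(\varepsilon_{s}+o(1))N$ distinct pairs $(\pi_{s}(A),T)$ with $A\in\cF_{s}$, $T\subseteq\sigma_{s}(A)$ and $|T|\le k-1$, where $\varepsilon_{s}=4^{k}s^{3(k-1)}2^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:centers}]
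For (i) we follow Haussler~\cite{Haussler}. Given $Y$, choose $A\in\cF$ uniformly and then $A'\in\cF(Y,A\cap Y)$ uniformly. Put $\theta(Y,z)=\mathbb{P}(z\in A\triangle A')$ and $\Delta(Y)=\E|A\triangle A'|=\sum_{z\notin Y}\theta(Y,z)$.

Fix $Z\subseteq[n]$, and let $p_{u}$ be the proportion of members with trace $u$ on $Z$. In the order on $\cF|_{Z}$ given by Lemma~\ref{lem:witness}, each trace differs in exactly one coordinate from at most $\tau$ later traces. Since $p_{u}p_{v}/(p_{u}+p_{v})\le\min(p_{u},p_{v})$, we obtain
\[
\sum_{z\in Z}\theta(Z\setminus\{z\},z)=\sum_{\substack{\{u,v\}\subseteq\cF|_{Z}\\|u\triangle v|=1}}\frac{2p_{u}p_{v}}{p_{u}+p_{v}}\le2\tau.
\]
Averaging over the sets $Z$ of size $j+1$ shows that a uniformly random $j$-set $Y$ satisfies $\E\Delta(Y)\le2\tau(n-j)/(j+1)$. This also holds for $j=n$.

Let $Y_{s}$ consist of the first $\lceil n/2^{s}\rceil$ elements in a random ordering of $[n]$. Then $\E\Delta(Y_{s})\le2\tau2^{s}$, so the expectation of $\sum_{s\ge1}\Delta(Y_{s})/(s^{2}2^{s})$ is at most $4\tau$. Fix an ordering with $\Delta(Y_{s})\le4\tau s^{2}2^{s}$ for all $s\ge1$. Let $c_{s}(U)$ be a member of $\cF(Y_{s},U)$ whose total distance to the other members is smallest. The average of $|\sigma_{s}(A)|$ over $\cF$ is then at most $\Delta(Y_{s})$, and Markov's inequality gives (i).

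For (ii), fix one member $A$ for each pair in question. Let $Z$ contain each element of $[n]$ independently with probability $p=1/(2R_{s})$, and call a pair \emph{selected} if $\sigma_{s}(A)\cap Z=T$. This has probability at least $p^{k-1}(1-p)^{R_{s}}\ge p^{k-1}/2$. A selected pair is determined by the trace of $A$ on $Y_{s}\cup Z$. Since $p<2^{-s}$, we have $|Y_{s}\cup Z|\le2^{1-s}n$ with probability $1-o(1)$. By~\eqref{eq:extremal}, the expected number of selected pairs is at most $(2^{k(1-s)}+o(1))N$. Finally, $2p^{1-k}2^{k(1-s)}=\varepsilon_{s}$.
\end{proof}

Note that $\sigma_{s}(A)$ is disjoint from $Y_{s}$, that $\cF_{0}=\cF$, and that $\pi_{s}(A)$ determines $\pi_{t}(A)$ for all $t\ge s$.

The restricted families may have unbounded size. We will cut them into cells of bounded size by prescribing a few elements of $\sigma_{s}(A)$. For a tuple $\by=(y_{1},\ldots,y_{a})$, let $\by^{-i}$ be the tuple with $y_{i}$ omitted. A \emph{cell} of level $t$ with \emph{label} $(U,\by)$ is a nonempty family $\Gamma\subseteq\cF_{t}$ such that, for every $A\in\Gamma$, we have $\pi_{t}(A)=U$ and $y_{1},\ldots,y_{a}$ are distinct elements of $\sigma_{t}(A)$. Let $w(\Gamma)$ be the number of coordinates on which the members of $\Gamma$ do not all agree.

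\begin{prop}\label{prop:cells}
After passing to a subsequence, there are constants $a,t\ge0$ and $B\ge1$, and a collection $\sC$ of $\Omega(N)$ cells of level $t$, each of size at most $B$, with pairwise distinct labels $(U,y_{1},\ldots,y_{a})$, such that one of the following holds.
\begin{enumerate}[(a)]
\item We have $a\le k-2$, and $|\Gamma|>K(w(\Gamma)+1)$ for all $\Gamma\in\sC$.
\item We have $a=k-1$, and $|\Gamma|>K$ for all $\Gamma\in\sC$. Each cell has a set $V(\Gamma)$ on which its members have distinct traces. For every $i\in[a]$, the triple $(U,\by^{-i},x)$ takes $o(N)$ values as $\Gamma$ ranges over $\sC$ and $x$ over $V(\Gamma)$.
\item We have $a\ge k$, and for every $i\in[a]$, the pair $(U,\by^{-i})$ takes $o(N)$ values on $\sC$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
For constants $a,s\ge0$, a \emph{frame} of rank $a$ and level $s$ is a family $\cG\subseteq\cF_{s}$ of size $\Omega(N)$, together with a tuple $\by(A)$ of $a$ distinct elements of $\sigma_{s}(A)$ for each $A\in\cG$, such that
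\begin{enumerate}[label=(F\arabic*)]
\item the map $A\mapsto(\pi_{s}(A),\by(A))$ is injective on $\cG$;
\item for every $i\in[a]$, the map $A\mapsto(\pi_{s}(A),\by^{-i}(A))$ takes $o(N)$ values on $\cG$.
\end{enumerate}
The family $\cF$ is a frame of rank $0$ and level $0$. A frame of rank at least $k$ gives (c), with $t=s$ and cells of size one. It therefore suffices to show that a frame of rank $a\le k-1$ gives (a), (b), or a frame of larger rank.

Take such a frame, with $|\cG|\ge\delta N$ for a constant $\delta>0$. Choose a constant $t>s$ with
\begin{equation}\label{eq:level}
4\tau/t\le\delta/8\qquad\text{and}\qquad K\,k!\,\varepsilon_{t}\le\delta/8.
\end{equation}
Let $\cG'$ consist of those $A\in\cG\cap\cF_{t}$ for which all entries of $\by(A)$ lie in $\sigma_{t}(A)$. Suppose that $A\in\cG\cap\cF_{t}$ and $y_{i}(A)\notin\sigma_{t}(A)$. Then $y_{i}(A)$ lies in
\[
\sigma_{s}(A)\triangle\sigma_{t}(A)=c_{s}(\pi_{s}(A))\triangle c_{t}(\pi_{t}(A)).
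\]
This set is determined by $\pi_{s}(A)$ and has at most $R_{s}+R_{t}$ elements. By (F1) and (F2), there are only $o(N)$ such members $A$. Together with Lemma~\ref{lem:centers}(i), this gives $|\cG'|\ge3\delta N/4$ for large $n$.

Partition $\cG'$ into cells of level $t$ according to the label $(\pi_{t}(A),\by(A))$. Let $B$ be the least integer such that the cells of size at most $B$ contain at least half of $\cG'$. Passing to a subsequence, we may assume that $B$ is constant or tends to infinity. In both cases, we will use that the set
\begin{equation}\label{eq:visible}
\nu(A)=\sigma_{t}(A)\cap Y_{s}=\pi_{s}(A)\triangle\bigl(c_{t}(\pi_{t}(A))\cap Y_{s}\bigr)
\end{equation}
has size at most $R_{t}$ for $A\in\cG'$, and that $\pi_{s}(A)$ and $(\pi_{t}(A),\nu(A))$ determine each other.

\begin{claim}\label{clm:bounded}
If $B$ is constant, then (a) or (b) holds.
\end{claim}

\begin{poc}
Suppose first that $a\le k-2$. A cell $\Gamma$ with label $(U,\by)$ gives $w(\Gamma)+1$ of the pairs counted in Lemma~\ref{lem:centers}(ii) at level $t$. These are $(U,\{y_{1},\ldots,y_{a}\})$, and $(U,\{y_{1},\ldots,y_{a},x\})$ for each coordinate $x$ on which two of its members differ. Each pair arises at most $k!$ times. By~\eqref{eq:level}, the cells with $|\Gamma|\le K(w(\Gamma)+1)$ contain at most $(\delta/8+o(1))N$ members altogether. The cells of size at most $B$ contain at least $3\delta N/8$ members. Hence $\Omega(N)$ cells satisfy $K(w(\Gamma)+1)<|\Gamma|\le B$, which gives (a).

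If $a=k-1$, the same count using only the pairs $(U,\{y_{1},\ldots,y_{a}\})$ gives $\Omega(N)$ cells with $K<|\Gamma|\le B$. Put $V(\Gamma)=\bigcup_{A\in\Gamma}\nu(A)$. By (F1), the members of a cell have distinct sets $\nu(A)$, and so distinct traces on $V(\Gamma)$. Each value of $(\pi_{s}(A),\by^{-i}(A))$ gives at most $R_{t}$ triples $(\pi_{t}(A),\by^{-i}(A),x)$ with $x\in\nu(A)$. Thus (F2) gives (b).
\end{poc}

\begin{claim}\label{clm:unbounded}
If $B$ tends to infinity, then along a subsequence there is a frame of rank greater than $a$.
\end{claim}

\begin{poc}
The cells of size at least $B$ contain more than half of $\cG'$, and there are at most $N/B=o(N)$ of them. After passing to a subsequence, we can choose a family $\cG''$ of $\Omega(N)$ members of these cells on which $|\nu(A)|$ equals a constant $j$. List $\nu(A)$ as $v_{1}(A)<\cdots<v_{j}(A)$. For $E\subseteq[j]$, let $N_{E}$ be the number of values taken on $\cG''$ by the map
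\[
A\mapsto\bigl(\pi_{t}(A),\by(A),(v_{i}(A))_{i\in E}\bigr).
\]
Then $N_{\emptyset}=o(N)$, while $N_{[j]}=|\cG''|$ by (F1). Pass to a subsequence on which every ratio $N_{E}/N$ converges. Let $E$ be minimal under inclusion among the sets with a positive limit, and note that $E\ne\emptyset$.

Keep one member for each of the $N_{E}$ values, and append $(v_{i}(A))_{i\in E}$ to its tuple $\by(A)$. All entries lie in $\sigma_{t}(A)$. They are distinct, because the new entries lie in $Y_{s}$ and the old ones do not. At level $t$, condition (F1) holds by construction. Condition (F2) holds for the new entries by the minimality of $E$. It holds for the old entries because $\pi_{t}(A)$ and all $v_{i}(A)$ are functions of $\pi_{s}(A)$. So we have a frame of rank $a+|E|$.
\end{poc}

After at most $k$ increases of the rank, we reach one of (a), (b) and (c).
\end{proof}

Fix a collection $\sC$ from Proposition~\ref{prop:cells}. We now arrange that its labels can be read from traces. Place each element of $[n]\setminus Y_{t}$, uniformly and independently, in one of $a+1$ classes $X_{0},X_{1},\ldots,X_{a}$. For a cell $\Gamma$ with label $(U,\by)$, the set $\bigcup_{A\in\Gamma}\sigma_{t}(A)$ has at most $BR_{t}$ elements. So with probability at least $(a+1)^{-BR_{t}}$, we have
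\begin{equation}\label{eq:isolated}
\bigl(A\triangle c_{t}(U)\bigr)\cap X_{i}=\{y_{i}\}\qquad\text{for all }A\in\Gamma\text{ and }i\in[a].
\end{equation}
Fix the classes so that $\Omega(N)$ cells satisfy~\eqref{eq:isolated}, and remove the other cells from $\sC$. Put $Y=Y_{t}\cup X_{1}\cup\cdots\cup X_{a}$. All members of a cell now have the same trace on $Y$. Among cells with the same $U$, the trace on $X_{i}$ and the entry $y_{i}$ determine each other for $i\in[a]$. In particular, distinct cells have distinct traces on $Y$.

\begin{lemma}\label{lem:casea}
Alternative (a) of Proposition~\ref{prop:cells} cannot hold.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:casea}]
Regard a cell $\Gamma$ as an $r$-timed family on the $w(\Gamma)$ coordinates where its members do not all agree. None of these coordinates is in $Y$. Under (a) we have $|\Gamma|>2q\,w(\Gamma)+1$, and $r\ge3(\tau q+2)$. By Lemma~\ref{lem:base}, some singleton $\{z\}$ with $z\notin Y$ is shattered $q$ times by $\Gamma$, and hence by the restricted family over $Y$ that contains $\Gamma$. These restricted families are distinct for the $\Omega(N)$ cells, which contradicts Lemma~\ref{lem:residual}.
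\end{proof}

We treat (b) and (c) together. Put $h=\min(a,k)$, which is positive since $k\ge2$, and put $Y^{*}=Y\setminus(X_{1}\cup\cdots\cup X_{h})$. Let $U^{*}(\Gamma)$ be the common trace of the members of $\Gamma$ on $Y^{*}$. For $i\in[h]$, call two cells \emph{$i$-adjacent} if their labels differ in the entry $y_{i}$ and nowhere else. The next lemma assigns to the cells intervals that are disjoint for adjacent cells.

\begin{lemma}\label{lem:localize}
After removing $o(N)$ cells from $\sC$, we can give each cell $\Gamma$ an interval $J(\Gamma)$ and a set $T(\Gamma)\subseteq[n]\setminus Y$ of size $k-h$ such that
\begin{enumerate}[(i)]
\item $\Gamma[J(\Gamma)]$ shatters $T(\Gamma)$, and $T(\Gamma)\subseteq V(\Gamma)$ under alternative (b);
\item $J(\Gamma)\cap J(\Gamma')=\emptyset$ whenever $\Gamma$ and $\Gamma'$ are $i$-adjacent for some $i\in[h]$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:localize}]
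For $i\in[h]$, a cell $\Gamma$ is determined by its entry $y_{i}$ and its trace $U_{i}$ on $Y\setminus X_{i}$. By Lemma~\ref{lem:residual}, only $o(N)$ cells have some $i\in[h]$ for which $\cF(Y\setminus X_{i},U_{i})$ shatters $\{y_{i}\}$ $q$ times. Remove these cells.

For a remaining cell $\Gamma$, apply Lemma~\ref{lem:pierce} to $\cF(Y\setminus X_{i},U_{i})$ and $\{y_{i}\}$ for each $i\in[h]$. Let $Q(\Gamma)$ be the union of the resulting sets, so that $|Q(\Gamma)|\le kq$. If $\Gamma'$ is $i$-adjacent to $\Gamma$, then by~\eqref{eq:isolated} its members lie in $\cF(Y\setminus X_{i},U_{i})$ and differ from the members of $\Gamma$ at $y_{i}$. Consequently, $Q(\Gamma)$ meets every interval that contains both an occurrence of a member of $\Gamma$ and an occurrence of a member of $\Gamma'$.

Every member of $\Gamma$ has at least $2(kq+1)$ occurrences, from which we can form $kq+1$ pairs with disjoint hulls. So it has two occurrences in a single component of $\mathbb{R}\setminus Q(\Gamma)$. Fix such a pair for each member. Under (b), we have $|\Gamma|>K\ge kq+1$, so we can choose two members whose pairs lie in the same component $G(\Gamma)$. They differ at some $x\in V(\Gamma)$, necessarily outside $Y$, and we set $T(\Gamma)=\{x\}$. Under (c), choose one member, let $G(\Gamma)$ be the component containing its pair, and set $T(\Gamma)=\emptyset$. In both cases, let $J(\Gamma)$ be the hull of the earlier occurrences in the chosen pairs. This gives (i).

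One of the later occurrences in the chosen pairs, say $O(\Gamma)$, lies strictly to the right of $J(\Gamma)$. Both $J(\Gamma)$ and $O(\Gamma)$ lie in $G(\Gamma)$. Suppose that $\Gamma$ and $\Gamma'$ are $i$-adjacent and $\xi\in J(\Gamma)\cap J(\Gamma')$. By symmetry, assume that $\max O(\Gamma')\le\max O(\Gamma)$. Then the interval $[\xi,\max O(\Gamma)]$ contains both $O(\Gamma)$ and $O(\Gamma')$. It also lies in $G(\Gamma)$ and so avoids $Q(\Gamma)$. This contradiction proves (ii).
\end{proof}

For $i\in[h]$, partition $\sC$ into \emph{$i$-lines} according to the value of $(U,\by^{-i},T(\Gamma))$. By (b) or (c), there are $o(N)$ such lines. Any two cells of an $i$-line are $i$-adjacent, so we may order the cells of the line from left to right by their disjoint intervals $J(\Gamma)$. Put $L=2h\cdot h!$, and cut each $i$-line into \emph{$i$-blocks} of $L$ consecutive cells, the last block possibly being shorter. There are at most $|\sC|/L+o(N)$ $i$-blocks. The \emph{span} of a block is the hull of the intervals $J(\Gamma)$ of its cells. Different blocks of one line have disjoint spans.

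\begin{prop}\label{prop:blocks}
After renumbering the indices $1,\ldots,h$, there are $\Omega(N)$ $1$-blocks with the following property. If $I$ is the span of the block, then for some cell $\Gamma$ in the block, with label $(U,\by)$, the family $\cF(Y^{*},U^{*}(\Gamma))[I]$ shatters the $k$-set $T(\Gamma)\cup\{y_{1},\ldots,y_{h}\}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
For $i\in[h]$, let $e_{i}(\Gamma)$ be the right endpoint of the span of the $i$-block containing $\Gamma$, and put $e_{h+1}(\Gamma)=\max J(\Gamma)$. Renumber the indices so that the collection $\sC_{h+1}$ of cells satisfying
\begin{equation}\label{eq:order}
e_{1}(\Gamma)\ge e_{2}(\Gamma)\ge\cdots\ge e_{h}(\Gamma)\ge e_{h+1}(\Gamma)
\end{equation}
has size at least $|\sC|/h!$. The last inequality holds automatically. For $i=h,h-1,\ldots,1$, obtain $\sC_{i}$ from $\sC_{i+1}$ by deleting the last cell of $\sC_{i+1}$ in every $i$-block that meets $\sC_{i+1}$. Then
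\[
|\sC_{1}|\ge\frac{|\sC|}{h!}-\frac{h|\sC|}{L}-o(N)=\frac{|\sC|}{2h!}-o(N)=\Omega(N).
\]

\begin{claim}\label{clm:moves}
Let $1\le i\le h+1$, $\Gamma\in\sC_{i}$ and $E\subseteq\{i,\ldots,h\}$. Then there is a cell $\Gamma'\in\sC$ whose label differs from that of $\Gamma$ exactly in the entries $y_{j}$ with $j\in E$, such that $T(\Gamma')=T(\Gamma)$ and $J(\Gamma')\subseteq[\min J(\Gamma),e_{i}(\Gamma)]$.
\end{claim}

\begin{poc}
We use downward induction on $i$. For $i=h+1$, take $\Gamma'=\Gamma$. Now let $i\le h$. If $i\notin E$, apply the induction hypothesis to $\Gamma\in\sC_{i+1}$ and use~\eqref{eq:order}.

Suppose that $i\in E$. Since $\Gamma$ was not deleted, its $i$-block contains a later cell $\Gamma^{*}\in\sC_{i+1}$. This cell is $i$-adjacent to $\Gamma$ and has the same set $T$. Moreover,
\[
\min J(\Gamma^{*})>\min J(\Gamma)\qquad\text{and}\qquad e_{i+1}(\Gamma^{*})\le e_{i}(\Gamma^{*})=e_{i}(\Gamma).
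\]
So the cell given by the induction hypothesis for $\Gamma^{*}$ and $E\setminus\{i\}$ is as required.
\end{poc}

Let $\Gamma\in\sC_{1}$ have label $(U,\by)$, and let $I$ be the span of its $1$-block. For $E\subseteq[h]$, take the cell $\Gamma'$ from Claim~\ref{clm:moves}. Then $J(\Gamma')\subseteq I$ and $U^{*}(\Gamma')=U^{*}(\Gamma)$. By~\eqref{eq:isolated}, for each $j\in[h]$, the members of $\Gamma'$ agree with $c_{t}(U)$ at $y_{j}$ if and only if $j\in E$. Also, $\Gamma'[I]$ shatters $T(\Gamma)$. Letting $E$ vary, we see that $\cF(Y^{*},U^{*}(\Gamma))[I]$ shatters $T(\Gamma)\cup\{y_{1},\ldots,y_{h}\}$. At least $|\sC_{1}|/L=\Omega(N)$ of the $1$-blocks contain a cell of $\sC_{1}$, and the proposition follows.
\end{proof}

Blocks from different lines may have overlapping spans, so Proposition~\ref{prop:blocks} is not yet a contradiction. Lemma~\ref{lem:intervals} deals with these overlaps.

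\begin{proof}[Proof of Theorem~\ref{thm:timed}]
The case $k=1$ is Lemma~\ref{lem:base}. For $k\ge2$, we continue with the sequence of counterexamples above. Call the blocks in Proposition~\ref{prop:blocks} \emph{successful}.

The cells of a $1$-line share the trace $U^{*}=U^{*}(\Gamma)$ and the $(k-1)$-set $P=T(\Gamma)\cup\{y_{2},\ldots,y_{h}\}$, which is disjoint from $Y^{*}$. Conversely, the pair $(P,U^{*})$ determines the line. Indeed, $U^{*}$ determines $U$ and $y_{h+1},\ldots,y_{a}$, while $T(\Gamma)=P\setminus Y$ and $P\cap X_{i}=\{y_{i}\}$ for $2\le i\le h$.

Fix a $(k-1)$-set $P$ disjoint from $Y^{*}$. Let $\cH_{P}\subseteq\cF|_{Y^{*}}$ consist of the traces $U^{*}$ for which $(P,U^{*})$ corresponds to a $1$-line, and let $\cI_{U^{*}}$ consist of the spans of the successful blocks in that line. These spans are pairwise disjoint. For each $z\notin P$, let $Q_{z}$ be the set given by Lemma~\ref{lem:pierce} for $\cF$ and $P\cup\{z\}$. Put $Q=\bigcup_{z\notin P}Q_{z}$, so that $|Q|\le\ell n$.

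If $I\in\cI_{U^{*}}$, then $\cF(Y^{*},U^{*})[I]$ shatters $P\cup\{y_{1}\}$ for some $y_{1}\notin P$, and hence $I$ meets $Q$. Next, let $I\in\cI_{U^{*}}$, $I'\in\cI_{U^{**}}$ and $z\in U^{*}\triangle U^{**}$. Both $\cF(Y^{*},U^{*})[I]$ and $\cF(Y^{*},U^{**})[I']$ shatter $P$. All members of one of these families contain $z$, and no member of the other does. So together they shatter $P\cup\{z\}$, and the hull of $I$ and $I'$ meets $Q_{z}$. Lemma~\ref{lem:intervals} now gives
\[
\sum_{U^{*}\in\cH_{P}}|\cI_{U^{*}}|\le3\ell n+3(\tau\ell+1)|\cH_{P}|.
\]
The sum of $|\cH_{P}|$ over all $P$ is the number of $1$-lines, which is $o(N)$. Summing over $P$ and using~\eqref{eq:extremal}, we find that there are at most $3\ell n^{k}+o(N)=o(N)$ successful blocks. This contradicts Proposition~\ref{prop:blocks}. Hence $f(n)/n^{k}$ is bounded, and the induction is complete.
\end{proof}

It remains to pass from lists to timed families. The required bound on the VC-dimension comes from the pigeonhole argument of~\cite{FFP}.

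\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cF=\{A_{1},\ldots,A_{N}\}$, and suppose that the list cannot be cut as stated. Then no $k$-set is shattered by $\ell$ pairwise disjoint segments, since such segments could be enlarged to cover the list.

Suppose that $\cF$ shatters a set $Z$ of size $m\ge k$. Choose $2^{m}$ members with distinct traces on $Z$. In the order of the list, form consecutive groups of $g=1+\sum_{j<k}\binom{m}{j}$ of these members. By Lemma~\ref{lem:sauer}, each group shatters a $k$-subset of $Z$, so $\lfloor2^{m}/g\rfloor\le(\ell-1)\binom{m}{k}$. This fails for large $m$. Therefore $\VC(\cF)\le d$ for some $d\ge1$ depending only on $k$ and $\ell$.

Give $A_{i}$ as occurrences $r(k,2\ell,d)$ disjoint intervals inside $(i,i+1)$. Suppose that $I_{1},\ldots,I_{2\ell}$ are disjoint intervals, listed from left to right, and that every $\cF[I_{j}]$ shatters the same $k$-set. Let $D_{j}=\{i:A_{i}\in\cF[I_{j}]\}$. Then $|D_{j}|\ge2$ and $\max D_{j}\le\min D_{j+1}$, so $\max D_{j}<\min D_{j+2}$. The sets $D_{1},D_{3},\ldots,D_{2\ell-1}$ thus lie in $\ell$ disjoint segments that shatter the same $k$-set, which is impossible. Hence $\cF$ shatters no $k$-set $2\ell$ times, and Theorem~\ref{thm:timed} gives $N\le C(k,2\ell,d)n^{k}$. This proves the first assertion.

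Finally, let $M$ be a $k\times\ell$ zero-one matrix, and suppose that $\ell$ consecutive segments shatter a $k$-set $S$. From the $j$th segment, choose a member whose trace on $S$, read in increasing order of the coordinates, is the $j$th column of $M$. The rows in $S$ and the chosen columns form a submatrix equal to $M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anstee}
R.~P. Anstee.
On a conjecture concerning forbidden submatrices.
\emph{J. Combin. Math. Combin. Comput.}, 32:185--192, 2000.

\bibitem{AC}
R.~P. Anstee and R.~Chen.
Forbidden submatrices: some new bounds and constructions.
\emph{Electron. J. Combin.}, 20(1):P5, 2013.

\bibitem{AF}
R.~P. Anstee and Z.~F\"uredi.
Forbidden submatrices.
\emph{Discrete Math.}, 62:225--243, 1986.

\bibitem{AS}
R.~P. Anstee and A.~Sali.
Sperner families of bounded VC-dimension.
\emph{Discrete Math.}, 175:13--21, 1997.

\bibitem{CXYZ}
T.-W. Chao, Z.~Xu, C.~H. Yip, and S.~Zhang.
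Uniform set systems with small VC-dimension.
\emph{Int. Math. Res. Not. IMRN}, (17):rnaf269, 2025.

\bibitem{CCT}
X.~Chen, Y.~Cheng, and B.~Tang.
On the recursive teaching dimension of VC classes.
In \emph{Advances in Neural Information Processing Systems 29}, pages 2164--2171, 2016.

\bibitem{CS}
K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II.
\emph{Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{Frankl}
P.~Frankl.
Traces of antichains.
\emph{Graphs Combin.}, 5:295--299, 1989.

\bibitem{FFP}
P.~Frankl, Z.~F\"uredi, and J.~Pach.
Bounding one-way differences.
\emph{Graphs Combin.}, 3:341--347, 1987.

\bibitem{FP}
P.~Frankl and J.~Pach.
On disjointly representable sets.
\emph{Combinatorica}, 4:39--45, 1984.

\bibitem{Furedi}
Z.~F\"uredi.
On finite set-systems whose every intersection is a kernel of a star.
\emph{Discrete Math.}, 47:129--132, 1983.

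\bibitem{GWXZ}
G.~Ge, H.~Wang, Z.~Xu, and Y.~Zhang.
Largest Sperner families with bounded VC-dimension.
arXiv:2611.06860, 2026.

\bibitem{Haussler}
D.~Haussler.
Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension.
\emph{J. Combin. Theory Ser. A}, 69:217--232, 1995.

\bibitem{HWLW}
L.~Hu, R.~Wu, T.~Li, and L.~Wang.
Quadratic upper bound for recursive teaching dimension of finite VC classes.
In \emph{Proceedings of the 30th Conference on Learning Theory}, 2017. arXiv:1702.05677.

\bibitem{MT}
A.~Marcus and G.~Tardos.
Excluded permutation matrices and the Stanley--Wilf conjecture.
\emph{J. Combin. Theory Ser. A}, 107:153--160, 2004.

\bibitem{Meroueh}
A.~M\'eroueh.
On forbidden submatrices.
arXiv preprint, 2015.

\bibitem{Sauer}
N.~Sauer.
On the density of families of sets.
\emph{J. Combin. Theory Ser. A}, 13:145--147, 1972.

\bibitem{Shelah}
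S.~Shelah.
A combinatorial problem; stability and order for models and theories in infinitary languages.
\emph{Pacific J. Math.}, 41:247--261, 1972.

\bibitem{TX}
T.~Tran and Z.~Xu.
Beating the Ahlswede--Khachatrian bound for the Erd\H{o}s--Frankl--Pach problem.
arXiv:2606.23469, 2026.

\bibitem{VC}
V.~N. Vapnik and A.~Ya. Chervonenkis.
On the uniform convergence of relative frequencies of events to their probabilities.
\emph{Theory Probab. Appl.}, 16:264--280, 1971.

\bibitem{ZG}
X.~Zhao and G.~Ge.
Katona's shadow equality persists under bounded VC-dimension.
arXiv:2611.24505, 2026.

\end{thebibliography}

\end{document}
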